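\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\pg{\mathfrak p}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cW{\mathcal W}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\di{\partial}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Proper special Lagrangian immersions]{Interpolation by proper special Lagrangian immersions of open three-manifolds}
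\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orientable open $3$-manifold admits a proper special Lagrangian immersion into $\C^3$, and hence is a properly immersed volume minimizing submanifold of $\R^6$. The immersion can be chosen to approximate a given one on a compact domain without holes, to interpolate it to any finite order on a closed discrete set on which it is proper, and to have prescribed Liouville class. The main tool is a deformation theorem of Riemann--Hilbert type for special Lagrangian immersions.

\medskip
\noindent\textbf{Keywords}\ special Lagrangian submanifold, calibration, directed immersion, Runge theorem, Weierstrass theorem.

\noindent\textbf{MSC (2020)}\ 53C38, 53D12, 53C42, 32E30.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Holomorphic functions on an open Riemann surface obey two classical existence principles: Runge approximation on compact sets without holes, and Weierstrass interpolation on closed discrete sets. Both are now known to hold for conformal minimal surfaces in $\R^n$ and for many classes of directed holomorphic curves. Approximation by proper immersions was developed in \cite{AL,AF14,AFL16}, and interpolation is due to Alarc\'on and Castro-Infantes \cite{AC}; see \cite{AFL21,AF26} for later work. These results rest on a Weierstrass representation, and so they concern surfaces. Here we prove them for a class of directed immersions in dimension three for which no such representation is available.

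Let $\omega$ be the K\"ahler form of $\C^3$ and $\Omega=dz_1\wedge dz_2\wedge dz_3$. An immersion $X\colon M\to\C^3$ of an oriented $3$-manifold is \emph{special Lagrangian} if
\[
X^*\omega=0,\qquad X^*\Im\Omega=0,\qquad X^*\Re\Omega>0.
\]
Harvey and Lawson \cite{HL} introduced these immersions and showed that they are calibrated by $\Re\Omega$. They are therefore minimal, and each compact piece has least volume among all integral currents with the same boundary. A manifold is \emph{open} if it is connected, noncompact, and has no boundary.

\begin{theorem}[Weierstrass interpolation for special Lagrangian immersions]\label{th:1}
Let $M$ be an oriented open $3$-manifold and $\Lambda\subset M$ be a closed discrete subset, possibly empty. Every proper map $\Lambda\to\C^3$ extends to a proper special Lagrangian immersion $M\to\C^3$, and every map $\Lambda\to\C^3$ extends to a complete one.
\end{theorem}

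Closed manifolds carry no minimal immersions into Euclidean space. Hence \emph{a connected $3$-manifold without boundary admits a proper special Lagrangian immersion into $\C^3$ if and only if it is orientable and noncompact}. This covers all knot complements, the Whitehead manifold, and orientable manifolds with infinitely generated fundamental group or uncountably many ends.

As far as we know, only special topological types were available before. The product of a holomorphic curve in $\C^2$ with a line, and the conormal bundle of a minimal surface in $\R^3$ \cite{HL,Bo}, are special Lagrangian for a suitable choice of coordinates. In this way the theory of surfaces realizes the product of any orientable open surface with $\R$. Other examples come from symmetry, integrable systems and gluing; see \cite{Jo,HK}. Without the condition on $\Omega$ one has the Gromov--Lees theorem on Lagrangian immersions \cite{Gr,Le}. If the target may vary, Bryant \cite{Br} realized every closed oriented real analytic Riemannian $3$-manifold as a special Lagrangian in some incomplete Calabi--Yau manifold.

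Theorem \ref{th:1} follows from a more precise result, parallel to \cite[Theorem 1.2]{AC}. Let $\alpha=\frac12\omega(z,dz)$, so that $d\alpha=\omega$. The class $[X^*\alpha]\in H^1(M;\R)$ of a Lagrangian immersion is its \emph{Liouville class}; it takes the place of the flux of a minimal surface. By a \emph{compact domain} we mean a smoothly bounded one, possibly disconnected, and \emph{near} a set means in an open neighborhood of it.

\begin{theorem}[Runge approximation with jet-interpolation]\label{th:2}
Let $M$ be an oriented open $3$-manifold, $\Lambda\subset M$ be a closed discrete subset, and $K\subset M$ be a compact domain such that $M\setminus K$ has no relatively compact components. Let $X$ be a special Lagrangian immersion into $\C^3$ defined near $K\cup\Lambda$, and let $\pg$ be a closed $1$-form on $M$ such that $X^*\alpha-\pg$ is exact near $K$. Then, given $k\ge1$, $X$ may be approximated in $C^\infty(K)$ by complete special Lagrangian immersions $\wt X\colon M\to\C^3$ with the following properties.
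\begin{enumerate}[\rm (I)]
\item $\wt X$ and $X$ have the same $k$-jet at every point of $\Lambda$.
\item $\wt X^*\alpha-\pg$ is exact on $M$.
\item If $X|_\Lambda$ is proper, then $\wt X$ is proper.
\end{enumerate}
\end{theorem}

The hypothesis in (III) is clearly necessary. Transverse double points of $3$-manifolds in $\R^6$ survive small perturbations, so the approximants cannot in general be injective. We do not decide which manifolds admit special Lagrangian \emph{embeddings}, nor do we treat dimensions above three.

We now outline the proof. The difficulty lies in properness: the whole boundary of a compact special Lagrangian must be moved far away, with no change of topology and almost no change in the interior. For surfaces one first sends out a finite set of boundary points along arcs, and then deals with the curves between them \cite{AL,AC}. We first send out the $1$-skeleton of a fine triangulation of the boundary, along thin walls. These are produced by the holonomic approximation theorem of Eliashberg and Mishachev \cite{EM}, followed by a correction of the phase.

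What is left of the boundary is a union of discs. We foliate each disc by arcs and place each arc on the axis of a large solid cylinder, taken from Borisenko's twisted conormal bundles \cite{Bo}. Our main technical result, Theorem \ref{th:RH}, then makes the immersion wind rapidly along this family of cylinders. Its model is the deformation $f(z)+z^Ng(z)$ of the Riemann--Hilbert method for holomorphic and null curves \cite{FG,AF15}. In dimension three there is no formula of this kind. We construct instead a solution to arbitrarily high order in the winding period, and correct it with the help of the maximum principle. Interpolation is obtained from finite dimensional sprays, in the spirit of \cite{AF14,AC}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the preliminaries. Section \ref{sec:merg} contains a Mergelyan theorem near $2$-dimensional polyhedra, and Section \ref{sec:RH} the Riemann--Hilbert theorem. They are combined in Section \ref{sec:proper} to give a properness lemma. The main theorems are proved in Section \ref{sec:proof}.

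\section{Preliminaries}\label{sec:prelim}

We fix $M$, $\pg$ and $k$ as in Theorem \ref{th:2}. We write $J$ for multiplication by $i$ in $\C^3$, so that $\omega(u,v)=\langle Ju,v\rangle$. A \emph{special plane} is the image of $\R^3$ under an element of $SU(3)$. We abbreviate special Lagrangian to SL.

An immersion $Y$ of a subset of $M$ \emph{has class $\pg$} if $Y^*\alpha-\pg$ is exact. Such an immersion is Lagrangian, and the property is preserved by precomposition with diffeomorphisms isotopic to the identity. A map is \emph{approximated on $C$ with interpolation} at a finite set $\Lambda\subset C$ if it is approximated in $C^\infty(C)$ by maps having the same $k$-jets at $\Lambda$.

\subsection{Exact deformations}
The \emph{phase} $\theta$ of a Lagrangian immersion $Y$ is defined by $Y^*\Omega=e^{i\theta}\vol$. The mean curvature vector is $J\nabla\theta$, and $Y$ is SL exactly when $\theta=0$ \cite{HL}. A normal vector field $V$ along $Y$ is determined by the $1$-form $\eta=\omega(V,dY)$, which may be prescribed freely. The first variation of $Y^*\Im\Omega$ in the direction $V$ is
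\begin{equation}\label{eq:var}
d\big(Y^*\iota_V\Im\Omega\big)=-d(\cos\theta\,*\eta);
\end{equation}
cf.\ \cite{Mc}. A tangent field $V$ has $\eta=0$ and contributes $d(\sin\theta\,\iota_V\vol)$.

Let $Y$ be defined near a compact domain $W$. A Weinstein neighborhood assigns to each function $f$ on $W$ with small differential a Lagrangian immersion $Y_f=Y+J\nabla f+O(|df|^2)$ with the same Liouville class. Its phase $\theta_f$ is a smooth function of the point, $df$ and $\Hess f$. For bounded Hessian, with eigenvalues $\kappa_j$,
\begin{equation}\label{eq:phase}
\theta_f=\theta+\sum_{j=1}^3\arctan\kappa_j+O(|df|).
\end{equation}
The linearizations of $f\mapsto\theta_f$ are elliptic and have no term of order zero. Their Dirichlet problems on $W$ are thus uniquely solvable, and the implicit function theorem applies in H\"older spaces. If $Y$ is SL, the linearization at $f=0$ is the Laplacian.

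\subsection{Jets}
The next lemma reduces interpolation to approximation with parameters.

\begin{lemma}\label{lem:spray}
Let $X$ be an SL immersion near a compact set $C$, and let $\Lambda\subset C$ be finite. There is a smooth family of SL immersions $X_\xi=X_{f_\xi}$ near $C$, with $\xi$ near the origin of a Euclidean space and $f_0=0$, with the following property. Let $B$ be a small closed ball about the origin. Let $Y_\xi$, $\xi\in B$, be a continuous family of SL immersions which is sufficiently close to $X_\xi$ in $C^{k+1}$ near $\Lambda$. Then some $Y_\xi$ has the same $k$-jets as $X$ at $\Lambda$, after precomposition with a diffeomorphism supported near $\Lambda$. This diffeomorphism tends to the identity as the radius of $B$ and the distance from $Y_\xi$ to $X_\xi$ tend to zero.
\end{lemma}

\begin{proof}
At $p\in\Lambda$ use a translation and an element of $SU(3)$ to arrange that $X(p)=0$ and the tangent plane is $\R^3$. Near $p$, the image of a nearby SL immersion $Y$ is a graph $\{x+i\nabla u(x)\}$. Let $j(Y)$ be the list of the derivatives $\di^\gamma u(0)$ with $1\le|\gamma|\le k+1$ and $\gamma_3\le1$, for all $p\in\Lambda$. The SL equation can be solved for $\di_3^2u$, so $j(Y)$ determines the $k$-jet of $\nabla u$ at $0$. If $j(Y)=j(X)$, the $k$-jets of $Y$ and $X$ therefore agree after a small reparametrization.

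The variation of $u$ along $X_{\epsilon f}$ is $f$, read in the coordinates $x$. SL submanifolds are real analytic \cite{Mo}, so the Cauchy--Kovalevskaya theorem gives local harmonic functions with any prescribed values of the listed derivatives. By the Lax--Malgrange theorem \cite{La,Ma}, a harmonic function near a finite union of small disjoint closed balls in an open Riemannian manifold is a limit of global harmonic functions. Hence there are finitely many harmonic functions, on a compact domain $W$ containing $C$ in its interior, whose lists form a basis.

Solve $\theta_f=0$ on $W$, taking small linear combinations of these functions as Dirichlet data. After a change of parameter we obtain a family with $j(X_\xi)=j(X)+\xi$. If $|j(Y_\xi)-j(X_\xi)|$ is less than the radius of $B$, Brouwer's theorem gives $\xi\in B$ with $j(Y_\xi)=j(X)$.
\end{proof}

\section{A Mergelyan theorem near polyhedra}\label{sec:merg}

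We first show that a small phase can be removed near a surface. The passage from a formal power series to a true solution follows an idea of Gromov \cite[\S2.3]{Gr}.

\begin{lemma}\label{lem:phase}
There are absolute constants $c,\delta_0>0$ with the following property. Let $Y$ be a Lagrangian immersion near a compact domain $W$ whose phase satisfies $|\theta|\le\delta\le\delta_0$ and vanishes near a compact set $C\subset\mathring W$. Let $S$ be a compact subset of an embedded two-sided surface in $\mathring W$. Then there is $f$ such that $Y_f$ is SL near $C\cup S$, is as close to $Y$ as desired in $C^0(W)$ and in $C^\infty(C)$, and satisfies $|dY_f-dY|\le c\delta$ in the metric induced by $Y$. The construction is continuous in compact families, provided that the phases vanish on a common neighborhood of $C$.
\end{lemma}

\begin{proof}
Let $\tau$ be the signed distance to the surface. We look for a series $\sum_{j\ge2}\tau^jf_j$, with coefficients on the surface, whose phase vanishes to infinite order in $\tau$. By \eqref{eq:phase} the first condition is $2f_2=-\tan\theta$. The coefficient of $\tau^j$ then determines $f_{j+2}$ from the previous coefficients. All the $f_j$ vanish at points near which $\theta\equiv0$.

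Let $\chi$ be a cut-off function on $\R$ equal to $1$ near $0$, and let $\chi_0$ be one on the surface equal to $1$ near $S$. Form the Borel sum $f'=\chi_0\sum\chi(\tau/\epsilon_j)\tau^jf_j$. If the $\epsilon_j$ are small enough, then $f'=0$ near $C$, $df'$ is as small as we wish, and $|\Hess f'|$ is at most an absolute multiple of $\delta$. The phase $\theta_{f'}$ vanishes near $C$, and it vanishes to infinite order along the part of the surface near which $\chi_0=1$.

Take a cut-off function $\chi_1$ supported in that part and equal to $1$ near $S$, and set $\chi_\epsilon=\chi_1\chi(\tau/\epsilon)$. Then $\chi_\epsilon\theta_{f'}\to0$ in $C^\infty(W)$ as $\epsilon\to0$. The implicit function theorem on the fixed domain $W$ gives solutions of
\[
\theta_{f'+u}=(1-\chi_\epsilon)\theta_{f'},\qquad u|_{bW}=0,
\]
with $u\to0$ in $C^\infty(W)$. The right side vanishes near $C\cup S$, so $f=f'+u$ is as required. All the choices can be made uniformly in a compact family.
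\end{proof}

A \emph{formal SL immersion} of an open set $U\subset M$ is a pair $(Y_0,A)$, where $Y_0\colon U\to\C^3$ is smooth and $A\colon TU\to\C^3$ is fibrewise linear, with $A^*\omega=0$, $A^*\Im\Omega=0$ and $A^*\Re\Omega>0$.

\begin{proposition}\label{pro:merg}
Let $(Y_0,A)$ be a formal SL immersion of $U$ which, near a compact set $C\subset U$, equals $(X,dX)$ for an SL immersion $X$ of class $\pg$. Let $\Lambda\subset C$ be finite, and let $P\subset U$ be a compact smooth polyhedron of dimension at most $2$. Given $\epsilon>0$, there are
\begin{itemize}
\item a diffeomorphism $g$ of $M$ which is isotopic to the identity, $\epsilon$-close to it in $C^0$, and equal to it near $C$, and
\item an SL immersion $Y$ of class $\pg$ near $C\cup g(P)$ with $|Y-Y_0|+|dY-A|<\epsilon$,
\end{itemize}
such that $Y$ approximates $X$ on $C$ as closely as desired, with interpolation at $\Lambda$.
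\end{proposition}

\begin{proof}
We use the holonomic $\mathcal R$-approximation theorem \cite[Theorem 13.4.1]{EM} in its relative form. It says that a formal solution of a locally integrable microflexible relation, given near a polyhedron of positive codimension, is $C^0$-approximated in the jet space by a genuine solution near a $C^0$-small isotopic image of the polyhedron. No change is made near a closed set where the formal solution is already genuine.

The relation defining Legendrian immersions is locally integrable and microflexible \cite[\S\S13.1, 13.3]{EM}. Consider pairs $(Y,\varphi)$, where $Y$ is an immersion into $\C^3$, $\varphi$ is a function, and $d\varphi=Y^*\alpha-\pg$. Adding a local primitive of $\pg$ to $\varphi$ identifies this relation locally with the Legendrian one, so the theorem applies to it. We obtain $g$ and an immersion $Y'$ of class $\pg$ near $C\cup g(P)$, equal to $X$ near $C$, with $(Y',dY')$ as close to $(Y_0,A)$ as we like. In particular its phase is as small as we like.

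Cut off the functions $f_\xi$ of Lemma \ref{lem:spray} outside a neighborhood of $C$. This gives a family $Y'_\xi$, for $\xi$ in a small ball, which equals $X_\xi$ near $C$. Apply Lemma \ref{lem:phase} to this family three times: to the vertices, the edges and the faces of $g(P)$. At each stage $C$ is enlarged by the previous skeleton, and $S$ is the part of the current skeleton outside a neighborhood on which the phase already vanishes. Thus $S$ is a disjoint union of compact subsets of open simplices, and it lies in a two-sided surface. The total change of the differential is at most an absolute multiple of the initial bound for the phase. Lemma \ref{lem:spray} selects a member of the resulting family with the required jets.
\end{proof}

\section{A Riemann--Hilbert theorem}\label{sec:RH}

Let $X$ be an SL immersion of class $\pg$ near a compact domain $K$. Let $Q\subset bK$ be a finite union of disjoint embedded squares, each with coordinates $(x,y)\in[0,1]^2$, and let $D\subset\C$ be the closed unit disc.

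The objects in this section depend on a small parameter $\lambda>0$. A family of smooth functions or tensors on a compact manifold, possibly with corners, is \emph{moderate} if each of its derivatives is $O(\lambda^{-\epsilon})$ for every $\epsilon>0$. It is \emph{negligible} if each of its derivatives is $O(\lambda^m)$ for every $m$. No regularity in $\lambda$ is required.

\begin{definition}\label{def:cyl}
A \emph{family of cylinders attached to $X$ along $Q$} consists, for each square, of a moderate map $L(x,y,\zeta)$ from $[0,1]\times[-\delta,1+\delta]\times D$ to $\C^3$, with $\delta>0$ fixed, such that the maps $L_x=L(x,\cdot,\cdot)$ satisfy the following conditions.
\begin{enumerate}[\rm (a)]
\item $L_x$ is a Lagrangian immersion, the inverse of its induced metric is moderate, and $L_x^*\Im\Omega$ is negligible.
\item On a fixed neighborhood of the \emph{axis} $\{\zeta=0\}$, $L$ does not depend on $\lambda$ and $L_x^*\Im\Omega=0$.
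\item At each $(x,y)\in Q$ we have $L(x,y,0)=X(x,y)$, and the tangent planes of $L_x$ and $X$ are different.
\end{enumerate}
\end{definition}

\begin{theorem}\label{th:RH}
Let $L$ be such a family. Let $K_0\subset\mathring K$ and $Q'\subset\mathring Q$ be compact, and let $r\in\mathbb N$ and $\epsilon>0$. For all small $\lambda$ there is an SL immersion $\wt X$ of class $\pg$ near $K$ satisfying the following.
\begin{enumerate}[\rm (i)]
\item $\|\wt X-X\|_{C^r(K_0)}<\epsilon$.
\item For every $p\in K$, either $|\wt X(p)-X(p)|<\epsilon$, or there is $(x,y)\in Q$ within distance $\epsilon$ of $p$ such that $\wt X(p)$ is within distance $\epsilon$ of $L(x,y,D)$.
\item For every $(x,y)\in Q'$, the point $\wt X(x,y)$ is within distance $\epsilon$ of $L(x,y,bD)$.
\end{enumerate}
If $X$ and $L$ depend continuously on a parameter in a compact set, with uniform bounds, then $\lambda$ can be chosen uniformly and $\wt X$ depends continuously on the parameter.
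\end{theorem}

The proof takes up the rest of the section. We use the notation of one square; all the squares are treated at the same time.

\subsection{The model along the axis}
At a point of $Q$ put $e=X_y/|X_y|$. Let $H$ be the Hermitian complement of $e$ in $\C^3$, and let $v\mapsto v^H$ be the projection onto $H$. On $H$ set $\Theta=\Im\Omega(\cdot,\cdot,e)$. There is an orthogonal complex structure $I$ on $H$ for which $\omega+i\Theta$ is a complex symplectic form (hyperk\"ahler rotation). Thus
\begin{equation}\label{eq:I}
\Theta(u,Iv)=\omega(u,v),\qquad \omega(u,Iv)=-\Theta(u,v).
\end{equation}
The special planes containing $e$ are the planes $\R e\oplus\ell$, where $\ell\subset H$ is an $I$-complex line. We write $\zeta\cdot v$ for scalar multiplication with respect to $I$.

Choose a collar coordinate $t\le0$ for $bK$ in $K$ such that, along $Q$, the vector $a:=X_t$ lies in $H$ and $X_x^H=Ia$. This is possible after replacing $x$ by $1-x$ if necessary. Reparametrize the discs $D$, smoothly in $(x,y)$ and fixing their centers, so that along the axis
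\[
(\di L/\di\Re\zeta)^H=:b,\qquad(\di L/\di\Im\zeta)^H=Ib.
\]
By (c), the vectors $a$ and $b$ form an $I$-complex basis of $H$.

Fix a small $t_0>0$. On $\cN=Q\times[-t_0,0]\times D$ define
\[
F(x,y,t,\zeta)=X(x,y,t)+L^\circ(x,y,\zeta),\qquad L^\circ=L(x,y,\zeta)-L(x,y,0).
\]
Then $F=X$ on $\{\zeta=0\}$, and $F=L_x$ on the \emph{slice} $\{x=\text{const},\,t=0\}$. Our first approximation to $\wt X$ is the restriction of $F$ to
\begin{equation}\label{eq:leaf}
\zeta=e^{w/\lambda},\qquad w=t+ix.
\end{equation}

To separate slow and fast variables we work on the hypersurface $\cW=\{|\zeta|=e^{t/\lambda}\}$ of $\cN$. It has coordinates $(x,y,s,\vartheta)$, where
\[
\zeta=\lambda e^{s+i\vartheta},\qquad t=\lambda(s+\log\lambda).
\]
It is foliated by the \emph{leaves} $\vartheta-x/\lambda=\text{const}$, one of which is \eqref{eq:leaf}. Set $\varrho=\lambda+|\zeta|$. The vector fields
\[
E_1=\varrho^{-1}\di_s,\qquad E_2=\varrho^{-1}(\di_\vartheta+\lambda\di_x),\qquad E_3=\di_y
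\]
form a frame tangent to the leaves. On the leaves, $\lambda\,d\zeta=\zeta\,dw$.

Let $e_j$ be the vector obtained from $E_jF$ by evaluating the partial derivatives of $F$ at $(x,y,0,0)$. Then $e_3=X_y$, while $e_j\equiv Y_j/\varrho$ modulo $\R e$ for $j=1,2$, where
\[
Y_1=\lambda a+\zeta\cdot b,\qquad Y_2=IY_1.
\]
The vectors $Y_1,Y_2$ are orthogonal, their common length is comparable to $\varrho$, and $\di_sY_1+\di_\vartheta Y_2=0$.

\subsection{Approximate solutions}
Let $\cB$ be the class of families of functions on $\cW$ whose derivatives of all orders in $(x,y,s,\vartheta)$ are $O(\lambda^{-\epsilon})$ for every $\epsilon>0$. If $u$ is moderate on $\cN$, then $u$ and $E_ju$ belong to $\cB$. For integers $m\ge0$ and $n$, let $S^{m,n}$ be the class of families whose derivatives of all orders are
\[
O\big(\lambda^{m-\epsilon}\,\varrho^{\,n}\,(|\zeta|/\varrho)^{1-\epsilon}\big)\qquad\text{for every }\epsilon\in(0,1).
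\]
The last factor expresses exponential decay as $s\to-\infty$, that is, towards the interior of $K$. We use the same notation for vector valued functions. The following rules are immediate:
\begin{equation}\label{eq:rules}
\begin{gathered}
\cB\,S^{m,n}\subset S^{m,n},\qquad S^{m,n}S^{m',n'}\subset S^{m+m',n+n'},\qquad S^{m+1,n}\subset S^{m,n+1}\subset S^{m,n},\\
\zeta\in S^{0,1},\qquad t\,S^{m,n}\subset S^{m+1,n},\qquad E_1S^{m,n},\ E_2S^{m,n}\subset S^{m,n-1}.
\end{gathered}
\end{equation}

We consider pairs $(Z,\varphi)$ consisting of a map into $\C^3$ and a real function. The \emph{error} of such a pair is the pair of forms
\[
\beta=Z^*\alpha-\pg-d\varphi,\qquad h=Z^*\Im\Omega.
\]
On $\cN$ and $\cW$ the form $\pg$ is pulled back from $K$, and on $\cW$ all forms are taken along the leaves. To \emph{correct} $(Z,\varphi)$ by $(V,f)$ is to replace it by $(Z+V,\ \varphi+f+\frac12\omega(Z,V))$. This changes $\beta$ into
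\begin{equation}\label{eq:beta}
\beta+\omega(V,dZ)+\tfrac12\omega(V,dV)-df.
\end{equation}
Two successive corrections amount to the single correction $(V+V',f+f'+\frac12\omega(V,V'))$.

Let $\cE^{m,n}$ be the class of pairs of leafwise forms $(\beta,h)$ such that
\[
\beta(E_j)\in S^{m,n+1}\quad(j=1,2,3),\qquad h(E_1,E_2,E_3)\in S^{m,n},
\]
and let $\cE^{m,\infty}=\bigcap_n\cE^{m,n}$.

\begin{definition}\label{def:type}
An \emph{approximate solution of type $(m,n)$} consists of a pair $(Z^K,\varphi^K)$ on $K$ and a pair $(Z,\varphi)$ on $\cW$ with the following properties.
\begin{enumerate}[\rm ({A}1)]
\item $Z^K=X+\lambda G^K$, with $G^K$ and $\varphi^K$ moderate on $K$. Moreover $Z=F+\lambda G+U$ and $\varphi=\varphi'+u$, where $U\in S^{1,1}$, $u\in S^{0,0}$, and $G,\varphi'$ are moderate on $\cN$ and restrict to $G^K,\varphi^K$ on $\{\zeta=0\}$.
\item The error of $(Z^K,\varphi^K)$ is $\lambda^m$ times a moderate pair. The error of $(Z,\varphi)$ is the sum of a \emph{layer part}, which lies in $\cE^{m,n}$, and a \emph{smooth part}. The latter is $\lambda^m$ times a moderate pair of forms on $\cN$, and its pull-back to $\{\zeta=0\}$ is the error of $(Z^K,\varphi^K)$.
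\end{enumerate}
\end{definition}

Condition (A1) gives $E_j(Z-F)\in\lambda\cB$, and Taylor's formula gives $E_jF-e_j\in t\cB+\zeta\cB+\bar\zeta\cB$. Hence
\begin{equation}\label{eq:freeze}
(E_jZ-e_j)\,S^{m,n}\subset S^{m,n+1}.
\end{equation}

\begin{lemma}\label{lem:restrict}
A moderate pair of forms $(\beta,h)$ on $\cN$ whose pull-backs to $\{\zeta=0\}$ and to all the slices vanish restricts to an element of $\cE^{1,-1}$. The same holds if the pull-backs to the slices are only negligible and vanish near the axis.
\end{lemma}

\begin{proof}
A negligible pair vanishing near $\{\zeta=0\}$ restricts to an element of every $\cE^{m,n}$, so it suffices to prove the first claim. On $E_1$ and $E_2$, the forms $dt,dx$ take values in $(\lambda/\varrho)\cB$, and $d\zeta,d\bar\zeta$ take values in $S^{0,0}$.

In $\beta$, the coefficients of $dt,dx,dy$ vanish for $\zeta=0$, and those of $d\zeta,d\bar\zeta,dy$ vanish for $t=0$. By \eqref{eq:rules} we get $\beta(E_j)\in S^{1,0}$.

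In $h$, the terms without $dy$ vanish on the leaves. The coefficient of $dt\wedge dx\wedge dy$ vanishes for $\zeta=0$, and that of $d\zeta\wedge d\bar\zeta\wedge dy$ vanishes for $t=0$. These two terms contribute elements of $S^{1,0}$. The remaining \emph{mixed} terms contain one of $dt,dx$ and one of $d\zeta,d\bar\zeta$, and they contribute elements of $S^{1,-1}$.
\end{proof}

\begin{lemma}\label{lem:start}
There is an approximate solution of type $(1,0)$.
\end{lemma}

\begin{proof}
Take $Z^K=X$, with $d\varphi^K=X^*\alpha-\pg$. Regard this pair as defined on $\cN$ and correct it by $(L^\circ,f)$, with $f$ to be chosen. Then $Z=F$. The smooth part of the error will be zero.

The form $\gamma=\omega(L^\circ,dX)+\frac12\omega(L^\circ,dL^\circ)$ is closed on each slice, because $L_x$ is Lagrangian, and it vanishes at the points with $\zeta=0$. So there is a moderate function $\psi(x,y,\zeta)=O(|\zeta|^2)$ such that $\gamma-d\psi$ pulls back to zero on each slice. Here $O(\cdot)$ refers to Taylor expansions with moderate coefficients. The $d\zeta$ and $d\bar\zeta$ components of $\gamma-d\psi$ do not depend on $t$, so they vanish identically. Its $dy$ component is $O(|t\zeta|)$. The remaining part is
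\[
\Re(c\,\zeta\,dw)+O(|\zeta|^2+|t\zeta|)\,dt+O(|\zeta|^2+|t\zeta|)\,dx,\qquad c=(\omega+i\Theta)(b,a).
\]
Put $f=\psi+\lambda\Re(c\zeta)$. On the leaves $d(\lambda c\zeta)=c\zeta\,dw+\lambda\zeta\,dc$, so the leading term cancels and $\beta(E_j)\in S^{1,1}$.

The form $h=F^*\Im\Omega$ satisfies the hypothesis of Lemma \ref{lem:restrict}, and by the proof of that lemma only its mixed terms can fail to lie in $S^{1,0}$. When their coefficients are evaluated at $t=\zeta=0$, they add up to
\[
\Im\Omega(e_1,e_2,e_3)=|X_y|\,\varrho^{-2}\,\Theta(Y_1,IY_1)=0.
\]
They therefore carry an extra factor $t$, $\zeta$ or $\bar\zeta$, and $h(E_1,E_2,E_3)\in S^{1,0}$.
\end{proof}

\subsection{Improving the error}
We alternate two corrections. The first acts on the fast variables and removes the layer part of the error to infinite order at the axis.

\begin{lemma}\label{lem:inner}
Let $m\ge1$, $n\ge-1$ and $m+n\ge1$. If there is an approximate solution of type $(m,n)$, then there is one of type $(m,\infty)$.
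\end{lemma}

\begin{proof}
Let $(\beta,h)\in\cE^{m,n}$ be the layer part of the error. We first pass to type $(m,n+1)$ by a correction with $V\in S^{m,n+1}\subset S^{1,1}$ and $f\in S^{m,n+2}$, leaving the smooth part and the pair on $K$ unchanged. The terms of degree two or more in $V$ lie in $\cE^{m,n+1}$, since $m+n\ge1$. By \eqref{eq:rules} and \eqref{eq:freeze}, we may also drop the derivatives of $V$ and $f$ in $x$ and $y$, and replace $E_jZ$ by $e_j$. It is thus enough to solve
\begin{gather*}
\omega(V,e_1)=\varrho^{-1}f_s-\beta(E_1),\qquad \omega(V,e_2)=\varrho^{-1}f_\vartheta-\beta(E_2),\qquad \omega(V,e_3)=-\beta(E_3),\\
\Im\Omega(V_s,e_2,e_3)+\Im\Omega(e_1,V_\vartheta,e_3)=-\varrho\,h(E_1,E_2,E_3).
\end{gather*}

Write $V=V^H+vJe$. The third equation determines $v\in S^{m,n+1}$. The first two become
\begin{equation}\label{eq:VH}
\omega(V^H,Y_1)=f_s-\gamma_1,\qquad\omega(V^H,Y_2)=f_\vartheta-\gamma_2,
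\end{equation}
with known functions $\gamma_1,\gamma_2\in S^{m,n+2}$. For any $f\in S^{m,n+2}$ they have a solution $V^H\in S^{m,n+1}$ in the span of $JY_1$ and $JY_2$. By \eqref{eq:I} and the identity $\di_sY_1+\di_\vartheta Y_2=0$, the left side of the last equation is
\[
\frac{|X_y|}{\varrho}\big(\Theta(V_s^H,Y_2)+\Theta(Y_1,V_\vartheta^H)\big)
=\frac{|X_y|}{\varrho}\big(\di_s\,\omega(V^H,Y_1)+\di_\vartheta\,\omega(V^H,Y_2)\big).
\]
In view of \eqref{eq:VH}, the system reduces to
\begin{equation}\label{eq:cylinder}
f_{ss}+f_{\vartheta\vartheta}=\di_s\gamma_1+\di_\vartheta\gamma_2-\varrho^2\,h(E_1,E_2,E_3)/|X_y|.
\end{equation}

The right side lies in $S^{m,\nu}$, where $\nu=n+2\ge1$. Up to a power of $\lambda$, the weight defining this class is comparable to $e^{(1-\epsilon)s}$ for $s\le0$ and to $e^{\nu s}$ for $0\le s\le\log(1/\lambda)$. On the $l$-th Fourier mode in $\vartheta$ the operator is $(\di_s-|l|)(\di_s+|l|)$. Invert $\di_s+|l|$ by integrating from the left endpoint of the $s$-interval. Invert $\di_s-|l|$ by integrating from the left endpoint if $l=0$, from $s=0$ if $1\le|l|\le\nu$, and from the right endpoint if $|l|>\nu$. Each integration preserves the weight, uniformly in $l$, up to a factor $O(\log(1/\lambda))$. The integrations commute with $\di_x$ and $\di_y$, derivatives in $s$ are estimated from the equation, and the Fourier coefficients of the right side decay faster than any power of $|l|$. So \eqref{eq:cylinder} has a solution $f\in S^{m,n+2}$.

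Now iterate. The accumulated corrections have increments $(V_j,f_j)\in S^{m,j+1}\times S^{m,j+2}$, $j\ge n$. Let $\chi$ be a cut-off function equal to $1$ near $0$, and put
\[
(V,f)=\sum_{j\ge n}\chi(\varrho/\epsilon_j)(V_j,f_j).
\]
If $\epsilon_j\to0$ fast enough, then, as in Borel's lemma, $(V,f)$ differs from the partial sum $\sum_{i<j}(V_i,f_i)$ by an element of $S^{m,j+1}\times S^{m,j+2}$, for every $j$. Such a difference changes the error by an element of $\cE^{m,j}$. Hence the correction by $(V,f)$ has type $(m,\infty)$.
\end{proof}

The second correction moves the cylinders and $K$ together.

\begin{lemma}\label{lem:outer}
If there is an approximate solution of type $(m,\infty)$, with $m\ge1$, then there is one of type $(m+1,-1)$.
\end{lemma}

\begin{proof}
Split the layer part of the error by a cut-off function of $s$. The piece supported in $\{s\le1\}$ lies in $\cE^{m+1,-1}$, because $\varrho\le4\lambda$ there. Express the piece supported in $\{s\ge0\}$ in the leafwise coframe $d\zeta,d\bar\zeta,dy$. Its coefficients, as functions of $(x,y,\zeta)$, vanish for $|\zeta|\le\lambda$. Their derivatives in $(x,y,s,\vartheta)$ are $O(\lambda^{m-\epsilon}|\zeta|^n)$ for all $n$, so they are $\lambda^m$ times moderate functions. We add this piece to the smooth part, and call the sum $\lambda^m(\beta,h)$. We also write $\lambda^m(\beta,h)$ for the error on $K$.

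We claim that there are moderate $V$ and $f$, defined on $\cN$ and on $K$ and compatible on $\{\zeta=0\}$, such that the forms
\begin{equation}\label{eq:lin}
\beta+\omega(V,dF)-df,\qquad h+d(F^*\iota_V\Im\Omega)
\end{equation}
vanish on $K$ (where $F=X$) and on every slice. On the slices we allow a negligible remainder which vanishes near the axis.

On a slice, let $V_L$ be the normal field with $\omega(V_L,dL_x)=df_L-\beta$. By \eqref{eq:var}, what remains is the Poisson equation $d*df_L=h+d*\beta$. Extend its right side in $y$ by a linear extension operator \cite{Se}. Solve it with zero boundary values on a fixed smooth domain lying between $[0,1]\times D$ and $[-\delta,1+\delta]\times D$. The mean curvature of $L_x$ is negligible, so $\Delta|L_x|^2\ge5$, and the maximum principle gives a moderate bound for $f_L$. The constants in the Schauder estimates \cite{GT} depend polynomially on the ellipticity and on the norms of the coefficients, as one sees by rescaling. Applying these estimates to $f_L$ and to its derivatives in $x$ shows that $f_L$ and $V_L$ are moderate.

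On $K$ solve the corresponding Poisson equation for $f_K$, taking as Dirichlet data an extension to $bK$ of the function $f_L(x,y,0)$ on $Q$. Let $V_K$ be the normal field with $\omega(V_K,dX)=df_K-\beta$. Along $Q$ we have
\[
\omega(V_K-V_L,X_y)=\di_y(f_K-f_L)=0.
\]
So $V_K-V_L$ lies in $\R e\oplus H$, which by (c) is the sum of the tangent planes of $X$ and $L_x$. Adding moderate tangent fields to $V_K$ and $V_L$, we arrange that $V_K=V_L$ along $Q$. This changes \eqref{eq:lin} only by a remainder of the allowed kind. The claim now holds with
\[
V=V_K(x,y,t)+V_L(x,y,\zeta)-V_L(x,y,0),
\]
and with $f$ defined in the same way.

Correct both pairs by $\lambda^m(V,f)$. This preserves (A1). The new error consists of $\lambda^m$ times the forms \eqref{eq:lin}, the piece set aside above, and the terms which are nonlinear in $V$ or involve both $V$ and $Z-F=\lambda G+U$. The first summand lies in $\cE^{m+1,-1}$ by Lemma \ref{lem:restrict}. Among the last terms, those containing $U$ lie in $\cE^{m+1,-1}$, since $E_jU\in S^{1,0}$. The others are $\lambda^{m+1}$ times moderate forms on $\cN$, and their pull-back to $\{\zeta=0\}$ is the new error on $K$.
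\end{proof}

\subsection{Proof of Theorem \ref{th:RH}}
By Lemmas \ref{lem:start}, \ref{lem:inner} and \ref{lem:outer}, there is an approximate solution of type $(m,-1)$ for every $m\ge2$. We fix one, with $m$ large.

\smallskip
\noindent\emph{Step 1: Gluing.} Restrict $(Z,\varphi)$ to the leaf \eqref{eq:leaf}, which we identify with $Q\times[-t_0,0]\subset K$. For $t\le-\sqrt\lambda$ we have $|\zeta|\le e^{-1/\sqrt\lambda}$, so by (A1) this pair differs negligibly from $(Z^K,\varphi^K)$. Using a cut-off function of $t/\sqrt\lambda$, form a pair which equals $(Z,\varphi)$ over $Q$ for $t\ge-\sqrt\lambda$, and equals $(Z^K,\varphi^K)$ wherever $t\le-2\sqrt\lambda$ and outside the collar. We call it $(Z,\varphi)$ again.

Let $\kappa\colon bK\to[0,1]$ be smooth, supported in $\mathring Q$, and equal to $1$ on $Q'$. Set
\[
T=-3(1-\kappa)\sqrt\lambda-\kappa\lambda^2,\qquad W=K\setminus\{t>T\}.
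\]
The new pair is well defined on $K\setminus\{t>T+\lambda^2/2\}$.

We measure derivatives with a fixed metric on $K$. Call a quantity \emph{tame} if it is $O(\lambda^{-C})$, and \emph{small} if it is $O(\lambda^{m-C})$. Here $C$ may depend on the number of derivatives involved, but not on $m$. Then $Z$ is tame and its error is small. The vectors $E_jZ$ are close to the $e_j$ near the axis. Away from the axis they are, up to $O(\lambda^{1-\epsilon})$, the images under $dL_x$ of a uniformly nondegenerate frame. Hence $Z$ is an immersion, and the inverse of its induced metric is tame.

\smallskip
\noindent\emph{Step 2: Making the immersion Lagrangian.} For a covector $\eta$ let $V(\eta)=-J\,dZ(\eta^\sharp)$, so that $\omega(V(\eta),dZ)=\eta$. Define $\Psi=Z+V$ on the cotangent bundle. By \eqref{eq:beta}, up to an exact form,
\[
\Psi^*\alpha-\pg=\varsigma+\beta+\sigma,\qquad\sigma=\tfrac12\omega(V,dV),
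\]
where $\varsigma$ is the tautological form. Since $Z^*\omega=d\beta$, the form $\sigma$ is the sum of a tame multiple of $|\eta|^2$ and a small multiple of $|\eta|$. So, for $C$ large and independent of $m$, the forms $d(\varsigma+\tau(\beta+\sigma))$, $0\le\tau\le1$, are nondegenerate on $\{|\eta|\le\lambda^C\}$, with tame inverses. The Moser vector field of this path is small on the zero section and has first derivatives $o(1)$. Its flow therefore exists up to time one on a tube of the same kind over $W$, and is tame.

Composing $\Psi$ with this flow gives a tame map $\Phi$ such that $\Phi^*\alpha-\pg-\varsigma$ is exact. Its restriction $Z_0$ to the zero section differs from $Z$ by a small map. For every $f$ with $df$ in the tube, $\Phi\circ df$ is an immersion of class $\pg$.

\smallskip
\noindent\emph{Step 3: Removing the phase.} The phase $\theta_f$ of $\Phi\circ df$ is a tame function of the $2$-jet of $f$, as long as $|df|+|\Hess f|\le\lambda^C$, and $\theta_0$ is small. Up to sign, the linearization at $f=0$ is the Laplacian of $Z_0$ plus a first order term with small coefficients. As in Lemma \ref{lem:outer}, $\Delta|Z_0|^2\ge5$. By the maximum principle and the Schauder estimates, the Dirichlet problem on $W$ has a tame solution operator $C^{r,1/2}\to C^{r+2,1/2}$.

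If $m$ is large enough, the contraction principle now gives a small solution of $\theta_f=0$ with $f|_{bW}=0$. It is smooth by elliptic regularity. Thus $\Phi\circ df$ is an SL immersion of $W$ of class $\pg$, and its $C^r$ distance from $Z$ tends to zero with $\lambda$.

\smallskip
Finally, precompose it with an embedding of a neighborhood of $K$ into $\mathring W$ which moves points by $O(\sqrt\lambda)$ along the $t$-lines, fixes $K_0$, and maps $K$ onto $K\setminus\{t>T-\lambda^2\}$. Call the result $\wt X$. Since $Z^K\to X$ smoothly, (i) holds. Over $Q$ and for $t\ge-2\sqrt\lambda$ we have $Z=L(x,y,e^{w/\lambda})+o(1)$, while $Z=X+o(1)$ elsewhere. This gives (ii). Points of $Q'$ correspond to $|\zeta|=e^{-2\lambda}$, which gives (iii) because $L$ is moderate.

Every step uses explicit formulas, linear solution operators, a flow, or a contraction. The cut-off functions and the numbers $\epsilon_j$ can be chosen uniformly in a compact family. This proves the statement on parameters and completes the proof. \qed

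\section{A properness lemma}\label{sec:proper}

We first construct the cylinders. They are twisted conormal bundles in the sense of Borisenko \cite{Bo}, with a highly oscillating twist.

\begin{lemma}\label{lem:cyl}
Let $X$ be an SL immersion near $K$ and $Q\subset bK$ be an embedded square. Assume that $\Im X$ is a local diffeomorphism into $\R^3$ at all points of $Q$, and that $\Im X|_Q$ is a polynomial in $(x,y)$. Given $\epsilon,R>0$, there is a family of cylinders attached to $X$ along $Q$ such that, for $(x,y)\in Q$ and small $\lambda$,
\[
|\Im L(x,y,\zeta)-\Im X(x,y)|<\epsilon\quad(\zeta\in D),\qquad|\Re L(x,y,\zeta)|>R\quad(\zeta\in bD).
\]
The construction is continuous and uniform in compact families of such immersions which have the same imaginary part near $Q$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a minimal surface in $\R^3$ with unit normal $\nu$, and let $u$ be any function on $\Sigma$. Consider the map
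\begin{equation}\label{eq:bor}
\Sigma\times\R\ni(q,\tau)\longmapsto\nabla u(q)+\tau\nu(q)+iq.
\end{equation}
Its tangent plane is spanned by $\nu$ and the vectors $(B+i)v$, $v\in T_q\Sigma$, where $B=\Hess u+\tau\,d\nu$ is symmetric and has trace $\Delta u$. So it is a Lagrangian immersion. Since $\det(B+i)=\det B-1+i\Delta u$, the pull-back of $\Im\Omega$ is $\pm\Delta u\,\vol_\Sigma\wedge d\tau$.

Near $Q$, the map $\Re X$ is locally a real analytic function of $\Im X$ \cite{Mo}. So $X|_Q$ is real analytic, and it extends to a larger square. Let $\nu(x,y)$ be a unit normal of the immersed surface $\Im X|_Q$. Bj\"orling's formula gives conformal minimal immersions $\Sigma_x(y+iv)$, defined for $|v|\le\eta$, with $\Sigma_x(y)=\Im X(x,y)$ and with normal $\nu$ along $v=0$. We take $\eta$ so small that $|\Sigma_x(y+iv)-\Sigma_x(y)|<\epsilon$. After decreasing $\eta$, there is a harmonic function $u_x$ on $\Sigma_x$ whose gradient along $v=0$ is the tangential part of $\Re X(x,y)$. Put $\tau_0=\langle\Re X,\nu\rangle$.

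Let $N=(\log\lambda)^2$, and let $\chi(v)$ be smooth, equal to $0$ for $|v|\le\eta/4$ and to $1$ for $|v|\ge\eta/2$. Set
\[
\wt u_x=u_x+\chi(v)\,e^{-N\eta}\,\Re\cos\big(N(y+iv)\big).
\]
This function is moderate on $\{|v|\le\eta\}$. Its Laplacian is supported in $\{\eta/4\le|v|\le\eta/2\}$ and is negligible, because $e^{-N\eta/2}$ is. On $\{|v|=\eta\}$ we have $|\nabla\wt u_x|\ge cN$ for some $c>0$ and all small $\lambda$.

Choose $R_1>R+\max|\tau_0|$. In the strip $\{(v,\tau):|v|\le\eta\}$ choose a smoothly bounded closed disc containing $[-\eta,\eta]\times[-R_1,R_1]$, and identify it with $D$, sending the origin to $0$. Define
\[
L(x,y,v,\tau)=\nabla\wt u_x+(\tau+\tau_0(x,y))\,\nu+i\,\Sigma_x,
\]
where $\nabla\wt u_x$, the normal $\nu$ of $\Sigma_x$, and $\Sigma_x$ are evaluated at $y+iv$. This is a reparametrization of \eqref{eq:bor}, so conditions (a) and (b) of Definition \ref{def:cyl} hold. Also $L=X$ on the axis. The tangent plane of $L_x$ contains the real vector $\nu$, whereas that of $X$ contains no nonzero real vector. This proves (c).

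The first inequality holds because $\Im L=\Sigma_x$. For the second, note that $|\Re L|^2=|\nabla\wt u_x|^2+(\tau+\tau_0)^2$, and that on $bD$ either $|v|=\eta$ or $|\tau|\ge R_1$. In a compact family the estimates of analyticity are uniform \cite{Mo}, so $\eta$ and $R_1$ can be fixed and $u_x$ varies continuously.
\end{proof}

\begin{lemma}\label{lem:proper}
Let $K\subset\wh K$ be compact domains such that $\wh K$ is obtained from $K$ by adding a collar, and let $\Lambda\subset\mathring K$ be finite. Let $R<R'$ be real numbers. Let $X$ be an SL immersion of class $\pg$ near $K$ with $|X|>R$ on $bK$. Then $X$ may be approximated on $K$, with interpolation at $\Lambda$, by SL immersions $\wt X$ of class $\pg$ near $\wh K$ such that
\[
|\wt X|>R\ \text{ on }\wh K\setminus\mathring K,\qquad|\wt X|>R'\ \text{ on }b\wh K.
\]
\end{lemma}

\begin{proof}
The set $X^{-1}(0)$ is discrete. Enlarging $K$ slightly if necessary, we may therefore assume that $R\ge0$. Identify $\wh K\setminus\mathring K$ with $bK\times[0,2]$, with coordinates $(p,\tau)$.

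\smallskip
\noindent\emph{Step 1: Choice of projections.} For a special plane $\Pi$, let $\pi_\Pi$ be the orthogonal projection onto $J\Pi$. In coordinates in which $\Pi=\R^3$, it is the imaginary part. Let $p\in bK$. Since $SU(3)$ is transitive on spheres, some $\Pi$ satisfies $X(p)\in J\Pi$. The special planes transverse to $dX(T_pM)$ are dense. So we can choose $\Pi$ such that $|\pi_\Pi X(p)|>R$ and $\pi_\Pi\circ dX_p$ is invertible.

By compactness, there are a triangulation of $bK$, a number $\delta>0$, and a projection $\pi_\sigma$ of this kind for each triangle $\sigma$, such that both conditions hold on $\sigma\times[0,\delta]$.

\smallskip
\noindent\emph{Step 2: The walls.} Choose smooth functions $\ell\colon[0,2]\to[0,\delta]$ and $\mu\colon[0,2]\to[1,\infty)$ with $\ell(\tau)=\tau$ and $\mu(\tau)=1$ near $0$, and with $\mu(1)$ large. Extend $(X,dX)$ from $K$ to a formal SL immersion by
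\[
Y_0(p,\tau)=\mu(\tau)X(p,\ell(\tau)),\qquad A_{(p,\tau)}=dX_{(p,\ell(\tau))},
\]
identifying tangent spaces by means of the product structure. On $\sigma\times[0,1]$ we have $|\pi_\sigma Y_0|>R$, and $\pi_\sigma\circ A$ is invertible. On $\sigma\times\{1\}$ we have $|\pi_\sigma Y_0|>R'$.

Let $P$ be the product of the $1$-skeleton of $bK$ with $[0,1]$. Apply Proposition \ref{pro:merg} with $C=K$ and a small $\epsilon$, and precompose the resulting immersion with $g$. We obtain an SL immersion $Y$ of class $\pg$ near $K\cup P$ which approximates $X$ on $K$ with interpolation at $\Lambda$. At the points of its domain, it satisfies
\begin{equation}\label{eq:walls}
\begin{gathered}
|\pi_\sigma Y|>R\ \text{ and }\ \pi_\sigma Y\text{ is a local diffeomorphism, near }\sigma\times[0,1];\\
|\pi_\sigma Y|>R'\ \text{ near }\sigma\times\{1\}.
\end{gathered}
\end{equation}

Choose a smooth function $u\colon bK\to(0,1]$ which equals $1$ near the $1$-skeleton and is such that $K'=K\cup\{(p,\tau):\tau\le u(p)\}$ lies in the domain of $Y$. Over the interior of each triangle $\sigma$, choose an embedded square $Q_\sigma\subset bK'$ and a compact set $Q'_\sigma\subset\mathring Q_\sigma$ whose interior contains the part of $bK'$ over $\sigma\cap\{u<1\}$. Then $|\pi_\sigma Y|>R'$ on the closure of $Q_\sigma\setminus Q'_\sigma$, and $|Y|>R'$ on the closure of $bK'\setminus\bigcup Q'_\sigma$.

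Approximate $\pi_\sigma Y|_{Q_\sigma}$ by a polynomial map and lift it through the local diffeomorphism $\pi_\sigma Y$. After a small isotopy of $bK'$ we may thus assume that $\pi_\sigma Y|_{Q_\sigma}$ is polynomial. The preceding inequalities are not affected.

\smallskip
\noindent\emph{Step 3: The discs.} Take the family $Y_\xi$ of Lemma \ref{lem:spray} near $K'$, with $\xi$ in a small ball. Reparametrize it near $bK'$ so that $\pi_\sigma Y_\xi=\pi_\sigma Y$ near each $Q_\sigma$. Lemma \ref{lem:cyl}, in the coordinates adapted to $\pi_\sigma$, attaches cylinders to $Y_\xi$ along $Q_\sigma$. On these cylinders $\pi_\sigma L$ is as close to $\pi_\sigma Y$ as we wish, and $|L|>R'+1$ for $\zeta\in bD$.

Apply Theorem \ref{th:RH} on $K'$, with $Q=\bigcup Q_\sigma$, $Q'=\bigcup Q'_\sigma$, and $K_0$ a neighborhood of $K$. Call the result $\wt Y_\xi$. By (ii), at each point either $\wt Y_\xi$ is close to $Y$, or the point is near some $Q_\sigma$ and $\pi_\sigma\wt Y_\xi$ is close to $\pi_\sigma Y$. By \eqref{eq:walls} it follows that $|\wt Y_\xi|>R$ on $K'\setminus\mathring K$, and that $|\wt Y_\xi|>R'$ on $bK'\setminus Q'$. By (iii), $|\wt Y_\xi|>R'$ on $Q'$ as well.

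By (i) and Lemma \ref{lem:spray}, some $\wt Y_\xi$, slightly reparametrized, approximates $X$ on $K$ with interpolation at $\Lambda$. Precomposing it with a diffeomorphism $\wh K\to K'$ which is the identity near $K$ gives $\wt X$.
\end{proof}

\section{Proof of Theorems \ref{th:2} and \ref{th:1}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
We may assume that $K$ is nonempty, adding a small ball and extending $X$ to it if necessary, and that $bK\cap\Lambda=\emptyset$. Choose compact domains $K=K_0\Subset K_1\Subset\cdots$ exhausting $M$, such that $M\setminus K_j$ has no relatively compact components and $bK_j\cap\Lambda=\emptyset$. Put $R_0=-1$ and
\[
R_j=\min\Big\{j,\ \inf_{p\in\Lambda\setminus K_j}|X(p)|-1\Big\},\qquad j\ge1.
\]
If $X|_\Lambda$ is proper, then $R_j\to\infty$. Starting with $X_0=X$, we construct SL immersions $X_j$ of class $\pg$ near $K_j$ with the following properties.
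\begin{enumerate}[\rm (1$_j$)]
\item $X_j$ is as close as desired to $X_{j-1}$ in $C^\infty(K_{j-1})$.
\item $X_j$ and $X$ have the same $k$-jets at $\Lambda\cap K_j$.
\item $|X_j|>R_{j-1}$ on $K_j\setminus\mathring K_{j-1}$.
\item $|X_j|>j$ on $bK_j$.
\end{enumerate}

Assume that $X_{j-1}$ has been found; note that $|X_{j-1}|>R_{j-1}$ on $bK_{j-1}$. Let $C=K_{j-1}\cup(\Lambda\cap K_j)$, and let $K'$ be $K_j$ with a thin collar removed, so that $C\subset\mathring K'$. Near $C$ we have an SL immersion of class $\pg$, equal to $X_{j-1}$ near $K_{j-1}$ and to $X$ near the other points of $C$.

This immersion extends to a formal SL immersion $(Y_0,A)$ near $K_j$ with $|Y_0|>R_{j-1}$ outside $\mathring K_{j-1}$. Indeed, the set $\{|z|>R_{j-1}\}$ is $2$-connected. So is the space of admissible linear maps $A$ at a point, which is homotopy equivalent to $SU(3)$. On a $3$-manifold there is therefore no obstruction to either extension.

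Let $C'$ be a compact neighborhood of $C$ near which $(Y_0,A)$ is genuine and of class $\pg$. Triangulate $K_j$ so finely that every simplex meeting $C$ lies in $C'$. Apply Proposition \ref{pro:merg} to $C'$ and to the $2$-skeleton, and precompose with $g$. We obtain an SL immersion $Y$ of class $\pg$, defined on $K_j$ minus finitely many disjoint closed balls contained in $\mathring K_j\setminus C$. It approximates the given immersion on $C$ with interpolation, and $|Y|>R_{j-1}$ outside $\mathring K_{j-1}$.

Since $M\setminus C$ has no relatively compact components, every component of $\mathring K_j\setminus C$ meets $\mathring K_j\setminus K'$. Hence an isotopy with compact support in $\mathring K_j\setminus C$ moves all the balls off $K'$. Precomposing $Y$ with the inverse of its final map, we get an immersion with the same properties which is defined near $K'$. Lemma \ref{lem:proper}, applied to $K'\subset K_j$ with $R=R_{j-1}$ and $R'=j$, now gives $X_j$. This closes the induction.

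If the approximations in (1$_j$) are close enough, then $X_j$ converges smoothly on compact sets to an SL immersion $\wt X\colon M\to\C^3$. It approximates $X$ on $K$ and satisfies (I) and (II), and the strict inequalities (3$_j$) and (4$_j$) hold for $\wt X$. A divergent path in $M$ meets $bK_j$ for all large $j$. By (4$_j$) its image is unbounded and so has infinite length. Thus $\wt X$ is complete. If $X|_\Lambda$ is proper, then (3$_j$) and $R_j\to\infty$ show that $\wt X$ is proper.
\end{proof}

Theorem \ref{th:1} is contained in the following corollary, which also prescribes the Gauss map on $\Lambda$.

\begin{corollary}
Let $M$ be an oriented open $3$-manifold and $\Lambda\subset M$ be a closed discrete subset. Given a map $z\colon\Lambda\to\C^3$ and a special plane $\Pi_p$ for each $p\in\Lambda$, there is a complete special Lagrangian immersion $\wt X\colon M\to\C^3$, with any prescribed Liouville class, such that $\wt X(p)=z(p)$ and $d\wt X(T_pM)=\Pi_p$ for all $p\in\Lambda$. If $z$ is proper, then $\wt X$ can be chosen proper.
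\end{corollary}

\begin{proof}
Choose disjoint balls about the points of $\Lambda$. On the ball about $p$ let $X$ be a chart onto a subset of the affine plane $z(p)+\Pi_p$, with $X(p)=z(p)$ and $X^*\Re\Omega>0$. Apply Theorem \ref{th:2} with $K=\emptyset$, $k=1$, and a closed form $\pg$ representing the given class.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} A. Alarc\'on and I. Castro-Infantes, \emph{Interpolation by conformal minimal surfaces and directed holomorphic curves}, Anal. PDE 12 (2019), 561--604.

\bibitem{AF14} A. Alarc\'on and F. Forstneri\v c, \emph{Null curves and directed immersions of open Riemann surfaces}, Invent. Math. 196 (2014), 733--771.

\bibitem{AF15} A. Alarc\'on and F. Forstneri\v c, \emph{The Calabi--Yau problem, null curves, and Bryant surfaces}, Math. Ann. 363 (2015), 913--951.

\bibitem{AF26} A. Alarc\'on and F. Forstneri\v c, \emph{Families of proper minimal surfaces}, arXiv:2605.19883.

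\bibitem{AFL16} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Embedded minimal surfaces in $\R^n$}, Math. Z. 283 (2016), 1--24.

\bibitem{AFL21} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Minimal surfaces from a complex analytic viewpoint}, Springer, 2021.

\bibitem{AL} A. Alarc\'on and F. J. L\'opez, \emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$}, J. Differential Geom. 90 (2012), 351--381.

\bibitem{Bo} A. Borisenko, \emph{Ruled special Lagrangian surfaces}, in: Minimal surfaces, Adv. Soviet Math. 15, Amer. Math. Soc., 1993, 269--285.

\bibitem{Br} R. L. Bryant, \emph{Calibrated embeddings in the special Lagrangian and coassociative cases}, Ann. Global Anal. Geom. 18 (2000), 405--435.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{FG} F. Forstneri\v c and J. Globevnik, \emph{Discs in pseudoconvex domains}, Comment. Math. Helv. 67 (1992), 129--145.

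\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{HK} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. 167 (2007), 223--294.

\bibitem{Jo} D. Joyce, \emph{Riemannian holonomy groups and calibrated geometry}, Oxford Univ. Press, 2007.

\bibitem{La} P. D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9 (1956), 747--766.

\bibitem{Le} J. A. Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976), 217--224.

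\bibitem{Ma} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier 6 (1955--56), 271--355.

\bibitem{Mc} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998), 705--747.

\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem{Se} R. T. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. 15 (1964), 625--626.

\end{thebibliography}

\end{document}
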